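\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\bT}{\mathbf T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}\ }
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\title{Almost anomalous dissipation for the Navier--Stokes equations\\[3pt]
from smooth initial data without forcing}
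\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every small viscosity $\nu$ we construct a smooth solution of the unforced
Navier--Stokes equations on $\R^3$ that dissipates at least
$\exp(-C|\log\nu|^{4/5})$ units of energy before time one. The initial data are
bounded in every Sobolev space, uniformly in $\nu$. Thus smoothness of the data
does not make the dissipation $O(\nu^\delta)$ for any $\delta>0$. For the Euler
equations, the same construction gives smooth solutions with uniformly smooth data
that are unbounded in every Besov space of positive order, including Onsager's.
A finite chain of localized layers amplifies a last wave of frequency $\lambda$
from a very small seed to amplitude $\lambda^{-o(1)}$. The phase means are solved
forward in time through the preceding layers. An analytic estimate that is uniform
in $\lambda$ then produces an exact solution.
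\end{abstract}

\tableofcontents

\section{Introduction: dissipation and amplification}

For $\nu\ge0$, consider
\begin{equation}\label{NS}
 \partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \dv u=0,\qquad x\in\R^3.
\end{equation}
By time $T$, a smooth solution loses the energy $\nu\int_0^T\|\nabla u\|_2^2\,dt$.
For smooth data this is $O(\nu)$ as long as the Euler solution stays smooth. The
zeroth law of turbulence predicts that at later times it need not tend to zero with
$\nu$. We prove that it can tend to zero more slowly than every power of $\nu$.

\begin{theorem}\label{main}
There are positive constants $\nu_0$, $C$ and $C^{(m)}$, $m\ge0$, with the following
property. For each $0<\nu<\nu_0$ there are a time $T_\nu\in(0,1)$ and a solution
$u^\nu\in\bigcap_mC([0,T_\nu];H^m(\R^3))$ of \eqref{NS} such that
\[
 \|u^\nu(0)\|_{H^m}\le C^{(m)}\quad\text{for all }m,\qquad
 \nu\int_0^{T_\nu}\|\nabla u^\nu\|_2^2\,dt\ge\exp\bigl(-C|\log\nu|^{4/5}\bigr).
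\]
\end{theorem}

\begin{theorem}\label{euler}
There are times $T_n\in(0,1)$ and solutions $u^n\in\bigcap_mC([0,T_n];H^m(\R^3))$ of
\eqref{NS} with $\nu=0$ such that $\|u^n(0)\|_{H^m}\le C^{(m)}$ for all $m,n$, while
\[
 \lim_{n\to\infty}\|u^n(T_n)\|_{B^s_{p,\infty}}=\infty
 \qquad\text{for every }s>0,\ 1\le p\le\infty.
\]
\end{theorem}

Both theorems are proved in Section~\ref{sec:end}. By weak--strong uniqueness,
Theorem~\ref{main} applies to every Leray--Hopf solution with these data. It falls
short of the zeroth law in two respects: the lower bound still tends to zero, and the
datum depends on $\nu$. Likewise, Theorem~\ref{euler} concerns a sequence of
solutions and not a single one. The exponent $4/5$ has not been optimized.

\subsection{The ray identities}

We use cylindrical coordinates $(r,\vartheta,z)$. For a meridional vector
$k=(k_r,k_z)$, put $k^\perp=(-k_z,k_r)$. Let $V$ be an axisymmetric velocity and
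$\Gamma=rV_\vartheta$. Along one of its particles define
\[
 M=\nabla_{r,z}(V_r,V_z),\qquad \zeta=\nabla_{r,z}\Gamma,\qquad
 E=-2\Gamma r^{-3}e_r,\qquad J'=(\tr M)J .
\]
Primes denote derivatives along the particle. If $V$ solves the Euler equations,
then $\zeta'=-M^T\zeta$.

Consider a wave $\eps v\sin(\lambda\varphi)$ whose axisymmetric phase $\varphi$ is
transported by $V$, and let $k=\nabla\varphi$. To leading order in $\lambda$, the
amplitude satisfies $k\cdot v=0$, and $v'+v\cdot\nabla V$ is parallel to $k$. Write
\begin{equation}\label{vform}
 v=v_m+\frac Ar\,e_\vartheta,\qquad v_m=\frac{W}{J|k|^2}\,k^\perp .
\end{equation}
Then $v_m'+Mv_m+AE$ is parallel to $k$, and $A'+v_m\cdot\zeta=0$. Since
$(Jk^\perp)'=M(Jk^\perp)$, we obtain
\begin{equation}\label{ray}
 k'=-M^Tk,\qquad W'=aA,\qquad A'=bW,\qquad
 a=-Jk^\perp\cdot E,\qquad b=-\frac{k^\perp\cdot\zeta}{J|k|^2}.
\end{equation}
Where the phase vanishes, and with $\alpha=\eps\lambda$, the wave adds
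\begin{equation}\label{adds}
 \alpha W\,\frac{k^\perp\otimes k}{J|k|^2}\quad\text{to }M,\qquad
 \alpha Ak\quad\text{to }\zeta .
\end{equation}
If $a$ and $W$ almost vanish at the same time, the wave briefly supplies a steep
unstable gradient with little shear. That gradient amplifies the next wave.

\subsection{The stage parameters and the last wave}

Let $R_*$ be a large absolute constant, chosen after all other constants. We use
any sequence satisfying
\begin{equation}\label{Rseq}
 R_*\le R_{-3}\le\exp((\log R_*)^2),\qquad \log R_{j+1}=(\log R_j)^2,
\end{equation}
and we put
\[
 \lambda_j=\exp(R_{j-1}^{1/4}),\qquad G_j=\exp(R_{j-1}^{1/5}),\qquad
 \Lambda_j=\lambda_{j-3}.
\]
For each fixed $C$, if $R_*$ is large, then for all $j\ge1$
\begin{equation}\label{scales}
 R_{j-1}^C\le R_j^{1/100},\quad R_{j+2}^C\le\Lambda_j,\quad
 \lambda_{j-1}^Ce^{R_{j-2}^C}\le e^{R_{j-1}^{1/8}},\quad
 G_j^C\le\lambda_j^{1/100}.
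\end{equation}
Layer $j$ has frequency $\lambda_j$. Its parent amplifies it by at least
$\exp(R_{j-1}^{1/3})$, which exceeds every power of $\lambda_j$. The layers $j<n$
stop at gradient $R_j^C$. The last wave, $j=n$, is instead allowed to reach
amplitude $G_n^{-C}=\lambda_n^{-o(1)}$. With $\nu\lambda_n^2=G_n^{-C}$, it
dissipates $\lambda_n^{-o(1)}$ units of energy.

There are two obstacles. First, each wave generates phase means, and the shear of
its parent could amplify these far more than the wave itself. We keep the phases of
the two preceding layers as independent angles. The means then vary slowly along
those layers and do not excite the shear instability. Second, the last wave has
gradient $\lambda_n^{1-o(1)}$, so an ordinary energy estimate loses the factor
$\exp(\lambda_n^{1-o(1)})$. We replace it by an analytic estimate in which the last
wave costs only a small part of the radius of analyticity.

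\subsection{Related work on dissipation}

Onsager \cite{On} connected anomalous dissipation with the loss of one third of a
derivative. Energy is conserved above that threshold \cite{CET}, and convex
integration gives nonconservative weak solutions below it \cite{Is}. Those weak
solutions are not known to arise from smooth data by smooth evolution. Drivas and
Eyink \cite{DE} showed that a uniform Besov bound above the threshold makes the
viscous dissipation decay like a power of $\nu$. Theorems~\ref{main} and
\ref{euler} show that uniform smoothness of the data gives no such bound.

Bru\`e and De Lellis \cite{BDL} proved anomalous dissipation for the forced
equations; see also \cite{BCC}. Their forces are uniformly bounded in H\"older
spaces of order less than one, and these forces drive the mixing. Jeong and Yoneda
\cite{JY} obtained enhanced dissipation without a force, from data that become rough
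as $\nu\to0$. I know of no earlier lower bound of size $\nu^{o(1)}$ for unforced
solutions with uniformly smooth data.

\subsection{Related work on layer constructions}

Successive amplification of localized layers is due to C\'ordoba and
Mart\'inez-Zoroa; see \cite{CMZ}. Unforced blowup from smooth data has been proved
for Euler by OpenAI \cite{OA,Z2} and by Alp\"oge, Buckmaster and Coiculescu
\cite{ABC}, and for axisymmetric Euler by Shao, Wei and Zhang \cite{SWZ}. For the
porous media equation it was proved by Zheng \cite{Z1} and Dai \cite{Dai}. These
theorems concern the blowup of derivatives. They do not address viscous dissipation
or norms below the Onsager threshold.

The starting point here is \cite{Z1}. From it and from \cite{OA} I take the lifted
equations, the splitting into means and oscillations, and the Gevrey-2 bookkeeping.
The ray equations go back to \cite{CC,LH}. Returning the vorticity amplitude to zero
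by shooting appears in \cite{AB}. Turning the next wave by an accelerating inclined
shear is attributed in \cite{SWZ} to Chen, Hou and Xiang, and Lemma~\ref{turn} is a
version of that mechanism. Carrying residuals to the next stage and truncating in
frequency are used in \cite{ABC}. I also use phase corrections as in Cheverry
\cite{Ch}, time weights as in Grenier \cite{Gr}, a change of unknown of Alinhac's
type \cite{Al}, and energy estimates with a shrinking radius as in \cite{LO}.

The new ingredients are the forward mean inverse of Section~\ref{sec:mean}, which
needs no bound on the pressure Hessian, and the exact viscous correction of a wave
of amplitude $\lambda^{-o(1)}$ in Section~\ref{sec:exact}. No blowup theorem is used.

\subsection*{Organization and notation}

Section~\ref{sec:ode} treats the ray equations. Sections~\ref{sec:calc}
and~\ref{sec:mean} give the calculus and the mean inverse, and
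Section~\ref{sec:layer} adds one layer. Section~\ref{sec:ind} closes the induction
and constructs an exact earlier history. Section~\ref{sec:exact} makes the last
approximation exact.

Constants $C,c$ are independent of the stage and of the sequence \eqref{Rseq}.
The Leray projection is $\PP$. For a function of an angle $\theta$, $\av g$ is its
average, $\{g\}=g-\av g$, and $\partial_\theta^{-1}$ is the primitive with zero
average. All fields are axisymmetric.

\section{Amplification and the next ready wave}\label{sec:ode}

In this section $R=R_j$ and $K=R_{j-1}^{C_1}$, where $C_1$ is an absolute constant.
Every fixed power of $K$ is at most $R^{1/100}$. Suppose that on $I=[\tau,t_*]$,
with $1/K\le|I|\le1$,
\begin{equation}\label{coef}
 \|M\|_{C^1}+\|\zeta\|_{C^1}+\|E\|_{C^2}\le K,\quad |E|\ge1,\quad
 \tfrac12\le J\le2,\quad \zeta'=-M^T\zeta+O(\lambda_j^{-1/2}).
\end{equation}

\begin{definition}
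A solution $(k,W,A)$ of \eqref{ray} on $I$ is \emph{$j$-ready} if:
\begin{itemize}
\item[(R1)] $K^{-1}\le|k|\le K$ and $|W|+|A|\le K$ on $I$;
\item[(R2)] at $t_*$ we have $a=0$, $a'b\ge K^{-1}$, $A=1$ and $W=-a'/(2R^2)$;
\item[(R3)] $A(t)\le A(t')$ whenever $t\le t'$ and $t_*-1/K\le t'\le t_*-2/R$.
\end{itemize}
\end{definition}

\begin{lemma}[Gain and turning]\label{turn}
There are absolute constants $m_1<m_2$ with the following property. Let $(k,W,A)$
be $j$-ready, let $\hat\tau\in[\tau,t_*-3/R]$, and set
\[
 \alpha(m)=m^4R^4\,\frac{J^2\,E\cdot k}{(a')^2}\Big|_{t=t_*},\qquad m\in[m_1,m_2].
\]
Suppose that $\hat M,\hat\zeta\in C^1(I)$ and $\hat E\in C^2(I)$ depend continuously
on $m$ and satisfy, in these norms,
\begin{equation}\label{newcoef}
 \hat M=M+\alpha W\frac{k^\perp\otimes k}{J|k|^2}+O(\lambda_j^{-1/2}),\quad
 \hat\zeta=\zeta+\alpha Ak+O(\lambda_j^{-1/2}),\quad
 \hat E=E+O(\lambda_j^{-1/2}).
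\end{equation}
Normalize $\hat J(t_*)=J(t_*)$. Then for some $m$ there are times
$t_*-2/R<t_c<t_*-1/R<\hat t_*<t_*$ and a $(j+1)$-ready solution
$(\kappa,\hat W,\hat A)$ of the hatted system on $[\hat\tau,\hat t_*]$. The
propagator of the equation for $\kappa$ is bounded by $R^C$ in both time directions.

Let $\Phi$ be the propagator for $(\hat W,\hat A)$. There are continuous weights
$\exp(-R^C)\le w\le\tilde w\le1$, with $w$ nondecreasing, such that:
\begin{itemize}
\item[(W1)] $w(t)/w(t')\ge\frac12\exp(R^{1/10}(t-t'))$ and
 $\|\Phi(t,t')\|\le R^Cw(t)/w(t')$ for $t\ge t'$;
\item[(W2)] $\|\Phi(t,t')\|\le R^C\tilde w(t)/\tilde w(t')$ for $t\le t'\le t_c$,
 and $|(\hat W,\hat A)(t_c)|\le R^Cw(t_c)$;
\item[(W3)] $\tilde w=w$ for $t\ge t_c$, and $\tilde w\le\exp(R^{1/8})w$ everywhere;
\item[(W4)] $\tilde w\le\exp(-R^{1/3})$ for $t\le t_c$.
\end{itemize}
\end{lemma}

\begin{proof}
Call an error \emph{tiny} if it is $O(R^C\lambda_j^{-1/2})$. Tiny errors are smaller
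than every fixed power of $1/R$. The matrix added in \eqref{newcoef} has zero trace,
so $\hat J-J$ is tiny.

\step{Step 1. The new wave vector.}
Put $t_0=t_*-1/R$ and $H(t)=A(t_0)-A(t)$. By \eqref{ray}, both $k$ and
$\zeta-\alpha Hk$ solve $\kappa'=-\hat M^T\kappa$ up to tiny errors. Their
determinant is $k^\perp\cdot\zeta$. The quantity $Jk^\perp\cdot\zeta$ is constant up
to a tiny error, and by (R2) its modulus is at least $K^{-C}$. Hence the propagator
is bounded by $R^C$, and there is an exact solution
\[
 \kappa=\zeta-\alpha Hk+\text{tiny},\qquad K^{-C}\le|\kappa|\le R^C,
\]
which depends continuously on $m$. Up to errors that are tiny in $C^1$,
\begin{equation}\label{ab}
 \hat a=-J\zeta^\perp\cdot E-\alpha Ha,\qquad
 \hat b=-\alpha A(t_0)\,b\,|k|^2/|\kappa|^2 .
\end{equation}

\step{Step 2. Rescaling near $t_*$.}
Write $\rho=t_*-t$, $a_1=a'(t_*)$ and $b_0=b(t_*)$. Taylor's formula and (R2) give
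\begin{equation}\label{taylor}
\begin{gathered}
 a=-a_1\rho+O(K^C\rho^2),\qquad W=\tfrac12a_1(\rho^2-R^{-2})+O(K^C\rho^3),\\
 H=\tfrac16a_1b_0(\rho-R^{-1})^2(\rho+2R^{-1})
   +O\bigl(K^C|\rho-R^{-1}|(\rho+R^{-1})^3\bigr).
\end{gathered}
\end{equation}
At $t_*$ the vectors $E$ and $k$ are parallel. So $-J\zeta^\perp\cdot E$ takes there
the value $h=-b_0(J^2E\cdot k)(t_*)$. Set
\[
 T_0=\frac1{mR},\qquad s=-\frac\rho{T_0},\qquad
 \sigma(s)=\frac{(s+m)^2(s-2m)}6,\qquad Z=\frac{\hat W}{hT_0}.
\]
Then $\alpha a_1^2b_0T_0^4=-h$. For $s\in[-3m,0]$ we have
$H=-a_1b_0T_0^3(\sigma+O(K^C|s+m|/R))$, and $|\alpha a_1b_0T_0^3|$ lies between
$RK^{-C}$ and $RK^C$. The amplitude equations become
\[
 Z_s=p\hat A,\qquad \hat A_s=gZ,\qquad p=\hat a/h,\qquad g=hT_0^2\hat b .
\]
By \eqref{ab}, for any fixed $\delta>0$ and as $R_*\to\infty$,
\begin{equation}\label{pg}
\begin{gathered}
 p=1-s\sigma+o(1)\ \text{ in }C^1,\qquad c\le g\le R^C,\\
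 g=\sigma^{-2}+o(1)\ \text{ for }|s+m|\ge\delta,\qquad
 g\ge R^2K^{-C}\ \text{ for }|s+m|\le R^{-1/2}.
\end{gathered}
\end{equation}
The last bound holds because $|\kappa|\le K^C$ on that interval.

\step{Step 3. The limiting equation.}
With $\xi=-s/m$ we have $s\sigma=m^4\xi(1-\xi)^2(2+\xi)/6$, which is strictly
log-concave on $0<\xi<1$. So there is $m_0$ such that $1-s\sigma$ has a double zero
in $(-m,0)$ for $m=m_0$ and two simple zeros for $m>m_0$. Let $s_b$ be the larger
zero. The slope there is positive, and $s_b\to0$ as $m\to\infty$.

Let $m_2$ be large and $\delta=1/(4m_2)$. Then $|s\sigma|\le1/6$ whenever
$|s+m|\le2\delta$ and $m\le m_2$. Consider the limiting system on $[-m+\delta,0]$,
with any nonzero datum $Z,\hat A\ge0$. Since $\sigma''=s$, the function
$\psi=|\sigma|\hat A$ solves
\[
 \psi''=\psi/\sigma^2,\qquad \psi(-m+\delta)\ge0,\qquad\psi'(-m+\delta)>0.
\]
Therefore $\hat A>0$ after the initial point. If $m=m_0$, it follows that $Z>0$ at
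the double zero. By compactness of the set of normalized data, $Z(s_b)>0$ for a
fixed $m_1$ slightly larger than $m_0$.

For $m=m_2$, put $Y=s+m-\delta$ and $q=\psi'/\psi$. Then
$(Y^2q)'\le1+Y^2/\sigma^2$. Also $|\sigma|\ge m(s+m)^2/3$, so
$\int Y^2\sigma^{-2}\,ds\le36/m$. At $s_b$ this gives
\[
 q\le\frac1Y+\frac{36}{mY^2}=\frac{1+o(1)}m,\qquad
 \frac{\sigma'}\sigma=\frac2{s+m}-\frac1{2m-s}=\frac{3+o(1)}{2m}
 \qquad(m\to\infty).
\]
As $Z=\sigma^2\hat A(q-\sigma'/\sigma)$, we get $Z(s_b)<0$ once $m_2$ is large. All
these signs hold with margins that are uniform over normalized data.

\step{Step 4. The gain and the choice of $m$.}
Return to the actual system. Let $t_c$ correspond to $s=-m-\delta$, and take
$Z=\hat A=1$ there. For $|s+m|\le2\delta$ we have $p\ge\frac12$, so both components
increase after $t_c$. The equation $(Z/\hat A)_s=p-g(Z/\hat A)^2$ gives
$R^{-C}\le Z/\hat A\le2$. Moreover $(\log(Z\hat A))_s\ge2\sqrt{pg}$. By \eqref{pg},
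\begin{equation}\label{gain}
 R^{2/5}\le\log\hat A\big|_{s=-m+\delta}\le R^C .
\end{equation}
After $s=-m+\delta$, the system is a small regular perturbation of the one in
Step~3. So $\hat A$ stays positive and comparable to its value at $-m+\delta$. The
function $p$ has two simple zeros; call the larger one $s_b$ again. The ratio
$(Z/\hat A)(s_b)$ is continuous in $m$. It is at least $c$ at $m_1$ and at most $-c$
at $m_2$. Choose $m$ so that it equals $-p_s(s_b)/(2T_0^2R_{j+1}^2)$, which is a
continuous $o(1)$ function of $m$. Let $\hat t_*$ correspond to $s_b$, and normalize
$\hat A(\hat t_*)=1$. This gives (R2).

The function $Z$ increases up to the first zero of $p$ and then decreases until
$s_b$. So it vanishes only once. By \eqref{taylor} for the new wave, this happens
after $\hat t_*-2/R_{j+1}$. Thus $\hat A$ increases on $[t_c,\hat t_*-2/R_{j+1}]$.

\step{Step 5. The history and the weights.}
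For $t\le t_c$ we have $\rho\ge(1+\delta/m_2)/R$, and
\[
 K^{-C}\rho^3\le H\le K^C\rho^3 .
\]
For $\rho$ below a suitable negative power of $K$, this follows from \eqref{taylor}.
For larger $\rho$ it follows from (R1) and (R3). Consequently $|\kappa|$ is
comparable to $|\alpha Hk|$, and \eqref{ab} gives
\[
 |\hat a|\le K^CR^4\rho^4,\qquad |\hat b|\le K^CR^{-4}\rho^{-6}.
\]
For every solution, the logarithmic derivative of $|\hat W|/(R^4\rho^5)+|\hat A|$
therefore has modulus at most $K^C/\rho\le R^{1/10}/\rho$.

For $|s+m|\le\delta$, let $w$ be $\hat A$ divided by its value at $s=-m+\delta$. Let
$w=1$ afterwards. For $t\le t_c$, with $\rho_c=t_*-t_c$, put
\[
 w=w(t_c)(\rho_c/\rho)^{R^{1/10}},\qquad \tilde w=w(t_c)(\rho/\rho_c)^{R^{1/10}},
\]
and let $\tilde w=w$ for $t\ge t_c$. The propagator bounds before $t_c$ were just
proved. For $|s+m|\le\delta$ the system preserves positivity, so every solution is
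dominated by a multiple of the positive one. Later, the rescaled coefficients are
bounded. This proves the bounds on $\Phi$. The remaining claims in (W1)--(W4) follow
from \eqref{gain} and $\rho/\rho_c\le R$.

In particular $\hat A$ is exponentially small before $t_c$, which completes (R3).
All the bounds required in (R1), in (R2), and for the norms in \eqref{coef} have the
form $R^CK^{C'}\le R^{C+1}$, with $C$ independent of $C_1$. This fixes $C_1$.
\end{proof}

\section{Profiles and a fixed Gevrey calculus}\label{sec:calc}

Fix a stage $j\ge1$ and an interval $I=[\tau,t_*]$ with $|I|\le3/R_{j-2}$. Put
\[
 \Lambda=\Lambda_j,\qquad N=R_{j+2},\qquad L=R_{j-2}^{1/2}.
\]
Thus $N\le\Lambda$, and $L|I|$ is as small as we wish.

\subsection{Profiles and traces}

The \emph{lower levels} are the positive integers among $j-2$ and $j-1$. Each has an
angle $\theta_l\in\R/2\pi\mathbb Z$. A \emph{profile} is a smooth function of $t$,
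$x$ and these angles. Level $l$ has two closed tubes $S_l^\circ\subset S_l$, defined
by conditions on $t$, $x$ and the earlier angles, and $S_{j-1}\subset S_{j-2}^\circ$.
It also has a phase $\varphi_l$, defined on $S_l$, which depends on the same
variables.

A profile is \emph{admissible} if, for each $l$, it is independent of $\theta_l$
outside $S_l^\circ$. On admissible profiles define, recursively in $l$,
\[
 D_\beta=\partial_\beta+\sum_l\lambda_l(D_\beta\varphi_l)\partial_{\theta_l},
 \qquad \beta\in\{t,1,2,3\},\qquad D=(D_1,D_2,D_3),\qquad k_l=D\varphi_l .
\]
These operators commute, since they are ordinary derivatives in the variables
$(t,x,\theta_l-\lambda_l\varphi_l)$. The \emph{trace} $g^\flat(t,x)$ is obtained by
substituting $\theta_l=\lambda_l\varphi_l$ successively. It satisfies
$(D_\beta g)^\flat=\partial_\beta g^\flat$. The same chain rule holds if only the
oldest angle is substituted.

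\subsection{Norms and transport}

Let $\|\cdot\|$ be the maximum of the $L^2$ and $L^\infty$ norms at a fixed time,
taken over the domain of the profile. With $\gamma$ ranging over derivatives in
time, space and the angles, put
\[
 [g]_\mu=\sup_{t,\gamma}\frac{\|\partial^\gamma g(t)\|}{\mu^{|\gamma|}\,|\gamma|!^2}.
\]
We use the classical Gevrey-2 calculus; see for example \cite[Section~4]{Z1}.
Products, reciprocals, compositions and inverse maps obey such bounds with constants
polynomial in those of the inputs. Raising $\mu$ by a polynomial factor reduces
$[g]_\mu$ to its zeroth-order part, up to an arbitrarily small polynomial error.

A number is \emph{moderate} if it is at most $\Lambda^C$. We write $g=\cO(B)$ if
$[g]_\mu\le CB$ for some moderate $\mu$. A profile is moderate if it is
$\cO(\Lambda^C)$.

For repeated inversions we need a time-dependent frequency. Let
$\mu(t)=\mu e^{C_0L(t-\tau)}\le2\mu$, with $C_0$ a large absolute constant. For a
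weight $w(t)$, and with $\gamma$ now free of time derivatives, put
\[
 |g|_{\mu,w}=\sup_{t,i,\gamma}
 \frac{\|\partial_t^i\partial^\gamma g(t)\|}{w(t)\,\mu(t)^{2i+|\gamma|}\,(i+|\gamma|)!^2}.
\]
Then $[g]_{4\mu^2}\le|g|_{\mu,1}\le[g]_\mu$. Leibniz's rule and
$\sum_i\binom ni^{-1}\le3$ give
\begin{equation}\label{alg}
 |fg|_{\mu,w}\le C|f|_{\mu,1}|g|_{\mu,w},\qquad
 |\partial g|_{(1+1/N)\mu,w}\le C\mu^2N^2|g|_{\mu,w}.
\end{equation}
So $CN$ successive differentiations enlarge $\mu$ only by a constant factor, and
each of them has moderate cost.

\begin{lemma}[Transport along a tube]\label{transport}
Let $\bT=\partial_t+\mathbf b\cdot\nabla_{x,\theta}$ preserve a tube of bounded
measure, with $|\nabla_{x,\theta}\mathbf b|\le L$. Let $\mathbf b$ and a matrix
$\mathcal N$ be moderate. Suppose that, along each characteristic, the propagator of
$\bT Y=\mathcal NY$ satisfies $\|\Phi(t,t')\|\le Qw(t)/w(t')$ for $t\ge t'$, with $Q$
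moderate. If $\mu\ge\Lambda^C$, then the solution of $\bT Y=\mathcal NY+f$ satisfies
\[
 |Y|_{\mu,w}\le CQ\bigl(|f|_{\mu,w}+[Y(\tau)]_\mu/w(\tau)\bigr).
\]
The analogous estimate holds from any starting time and in either time direction.
\end{lemma}

\begin{proof}
At a point of the tube put $|y|_t=\sup_{t'\ge t}|\Phi(t',t)y|/w(t')$. This norm lies
between $|y|/w(t)$ and $Q|y|/w(t)$, and the homogeneous equation does not increase
it. Let $\mathcal X$ be the supremum of $|\partial^\gamma Y|_t/(\mu(t)^nn!^2)$ over
the tube and over $n=|\gamma|\le n_1$, with $n_1$ fixed.

Apply $\partial^\gamma$ to the equation. The terms with one derivative on
$\mathbf b$ are scalar multiples of derivatives of $Y$ of order $n$. They total at
most $CnL\mu(t)^nn!^2\mathcal X$. Their time integral is at most
$(C/C_0)\mu(t)^nn!^2\mathcal X$. For $i\ge2$ we have
$\binom ni\,i!^2(n-i+1)!^2\le4\,n!^2$. Hence the terms with at least two derivatives
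on $\mathbf b$, or at least one on $\mathcal N$, total at most
$\mu(t)^nn!^2\mathcal X$ when $\mu\ge\Lambda^C$. Since $|I|$ is small, Duhamel's
formula gives
\[
 \mathcal X\le\tfrac12\mathcal X+Q\bigl(|f|_{\mu,w}+[Y(\tau)]_\mu/w(\tau)\bigr),
\]
uniformly in $n_1$.

Time derivatives follow by induction from
$\partial_tY=-\mathbf b\cdot\nabla Y+\mathcal NY+f$. The right side costs a moderate
multiple of $\mu$, whereas the norm allows $\mu^2$.
\end{proof}

The same proof applies to the transport equation for an inverse flow map, with
$\|\nabla\mathbf b(t)\|_\infty$ in place of $L$. On a time interval of length at
most one it gives the following:
\begin{equation}\label{flow}
\begin{gathered}
 \text{if }[\mathbf b]_\mu\le\mu\text{ and }\textstyle\int\|\nabla\mathbf b\|_\infty\,dt\le\mathsf y,
 \text{ then the flow }X\text{ satisfies}\\
 [X-\mathrm{id}]_{\mu'}+[X^{-1}-\mathrm{id}]_{\mu'}\le\mu',\qquad
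 \mu'=(\mu e^{\mathsf y})^C .
\end{gathered}
\end{equation}

\section{The mean equation over the preceding layers}\label{sec:mean}

At stage $j$ we are given admissible velocities $V_{j-3},V_{j-2},V_{j-1}$. Each
$V_l$ is independent of the angles after $\theta_l$, so $V_{j-3}$ depends only on
$(t,x)$. For $l\le0$, $V_l$ is the fixed base flow $V_0$. Put
\[
 V=V_{j-1},\qquad \bT_l=D_t+V_{l-1}\cdot D,\qquad \bT=\bT_j .
\]
We are also given a particle of $V^\flat$, called the \emph{core}. It stays close to
$(r,z)=(1,0)$. Rotating it and evaluating the phases on it gives the \emph{lifted
core circle}. The standing hypotheses are as follows.
\begin{itemize}
\item[(H1)] $V_l=\cO(1)$ and $|DV_l|\le R_l^C$. For some admissible pressure $P$,
 both $D_tV+V\cdot DV+DP$ and $D\cdot V$ are $\cO(e^{-R_{j+1}})$. The divergence
 $D\cdot V$ is supported in $|x|\le3$.
\item[(H2)] For each lower level, $V_l-V_{l-1}=U_l+\cO(\lambda_l^{-3/2})$. Here $U_l$
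 is supported in $S_l^\circ$ and has zero $\theta_l$-average, and $\lambda_lU_l$ is
 moderate. Both tubes are invariant under $\bT_l$. On $S_l$, the profiles
 $\varphi_l$ and $k_l$ are moderate, and
 \[
  k_l\cdot U_l=\cO(\lambda_l^{-3/2}),\quad \bT_l\varphi_l=\cO(\lambda_l^{-3/2}),\quad
  |k_l|+|k_l|^{-1}+|\bT_lk_l|\le R_{l-1}^C .
 \]
\item[(H3)] If $j\ge2$, then $S_{j-1}^\circ$ contains the
 $\Lambda^{-2}$-neighborhood of the lifted core circle.
\end{itemize}
By (H2), for $l'\ge l$ the coefficient of $\partial_{\theta_l}$ in $\bT_{l'}$ is
\begin{equation}\label{speed}
 \lambda_l\bigl(\bT_l\varphi_l+(V_{l'-1}-V_{l-1})\cdot k_l\bigr)=\cO(\lambda_l^{-1/3}).
\end{equation}
Hence every $\bT_l$ is a small perturbation of $\partial_t+V_{j-3}\cdot\nabla_x$.
Its Lipschitz constant in $(x,\theta)$ is at most $L$. The large gradients of the
two lower layers do not enter this constant.

Write
\[
 \mathcal L(\delta,p)=(\bT\delta+\delta\cdot DV+Dp,\ D\cdot\delta).
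\]

\begin{proposition}\label{mean}
Let $w$ be nondecreasing, with
$w(t)/w(t')\ge\frac12\exp(R_{j-1}^{1/10}(t-t'))$ for $t\ge t'$. Let $f=(f^u,f^d)$ be
admissible, with $f^d$ supported in $|x|\le3$. There is an admissible pair
$(\delta,p)$, linear in $f$, such that for every sufficiently large moderate $\mu$,
and $\mu'=(1+C/N)\mu$,
\[
 |\delta|_{\mu',w}\le\Lambda^C|f|_{\mu,w},\qquad
 |\mathcal L(\delta,p)-f|_{\mu',w}\le\lambda_{j-2}^{-1/5}|f|_{\mu,w}.
\]
The divergence error is again supported in $|x|\le3$.
\end{proposition}

\begin{proof}
Averaging successively in the angles, write $f=f_0+\sum_lf_l$. The part $f_0$
depends only on $(t,x)$. The part $f_l$ is independent of later angles, has zero
$\theta_l$-average, and is supported in $S_l^\circ$. We construct
$\delta=\delta_0+\sum_l\delta_l$ in increasing order of level.

\step{Step 1. The part without angles.}
Let $\delta_0$ solve the Euler equations linearized at $V_{j-3}$, with momentum
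source $f_0^u$ and divergence $f_0^d$. To do so, subtract $\nabla\Delta^{-1}f_0^d$,
which is controlled in $L^2$ because $f_0^d$ has bounded support. Solve for the
solenoidal remainder with zero datum at $\tau$. The projection $\PP$ commutes with
derivatives, and $|\nabla V_{j-3}|\le L$. So the $L^2$ energy estimates for the
derivatives give the inequalities in the proof of Lemma~\ref{transport}, with $Q=2$.
Sobolev embedding costs two more derivatives. Thus
$|\delta_0|\le\Lambda^C|f|$.

\step{Step 2. An oscillating level.}
Let $D^-$ denote $D$ with $\theta_l$ frozen. Solve
\begin{gather*}
 \bT_lv+v\cdot DV_{l-1}+k_l\partial_{\theta_l}\pi
   =f_l^u-(\delta_{<l}\cdot k_l)\,\lambda_l\partial_{\theta_l}U_l,\qquad k_l\cdot v=0,\\
 \partial_{\theta_l}\beta=f_l^d-D^-\cdot v,\qquad v(\tau)=0,
\end{gather*}
where $\delta_{<l}$ is the sum of the earlier parts. Differentiating $k_l\cdot v=0$
determines $\partial_{\theta_l}\pi$. What remains is an ordinary differential
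equation for $v$ along $\bT_l$. Its coefficient is bounded by
$R_{j-2}^C\le R_{j-1}^{1/10}$. Lemma~\ref{transport} therefore applies with $Q=2$.
The source has zero $\theta_l$-average and is supported in $S_l^\circ$, and the
solution inherits both properties. Hence $v,\pi,\beta$ are bounded by
$\Lambda^C|f|$. Put
\[
 \delta_l=v+\frac{\beta\,k_l}{\lambda_l|k_l|^2},\qquad p_l=\frac\pi{\lambda_l}.
\]

\step{Step 3. The errors.}
The operator $D^-$ costs at most $\lambda_{l-1}\Lambda^C\le\lambda_l^{1/100}$. So
$\lambda_l^{-1}D^-\pi$, and all uncancelled terms containing $\beta/\lambda_l$, are
bounded by $\lambda_l^{-1/2}|f|$. By (H2) and \eqref{speed},
$(\bT-\bT_l)\delta_l$ is bounded by $\lambda_l^{-1/4}|f|$. Finally,
\[
 \delta_l\cdot D(V-V_{l-1})
 =\sum_{l'\ge l}(\delta_l\cdot k_{l'})\,\lambda_{l'}\partial_{\theta_{l'}}U_{l'}
\]
up to an error bounded by $\lambda_l^{-1/4}|f|$. The term $l'=l$ is small because
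$\delta_l\cdot k_l=\beta/\lambda_l$. The terms $l'>l$ were included in the source at
level $l'$. The same comparison applies to $\delta_0$, with $V_{j-3}$ in place of
$V_{l-1}$ and with $l'$ running over all lower levels. Only a bounded number of
derivatives was used, so \eqref{alg} completes the proof.
\end{proof}

\section{A finite-order approximation with one more layer}\label{sec:layer}

Put $\lambda=\lambda_j$ and $G=G_j$, and introduce a new angle $\theta$. The
operators $D_t,D$ still involve only the lower angles. We seek a velocity
$\bar u+\tilde u$ and a pressure $\bar p+\lambda^{-1}\pi$, where only $\tilde u$ and
$\pi$ depend on $\theta$ and both have zero average. The new phase $\varphi$ is also
unknown. Set
\[
 k=D\varphi,\qquad \omega=-\partial_\theta^{-1}D\cdot\tilde u .
\]
For $\mathbf Z=(\bar u,\bar p,\varphi,\tilde u,\pi)$, define $\cG(\mathbf Z)$ by
\begin{equation}\label{system}
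\begin{aligned}
 \cG^u&=D_t\bar u+\bar u\cdot D\bar u+D\bar p
        +D\cdot\av{\tilde u\otimes\tilde u}-\nu D^2\bar u,
 &\cG^d&=D\cdot\bar u,\\
 \cG^\varphi&=D_t\varphi+\bar u\cdot D\varphi,
 &\cG^n&=k\cdot\tilde u-\lambda^{-1}\omega,\\
 \cG^o&=D_t\tilde u+\bar u\cdot D\tilde u+\tilde u\cdot D\bar u
        +k\partial_\theta\pi+\lambda^{-1}D\pi\\
      &\qquad+\{\tilde u\cdot D\tilde u+\omega\partial_\theta\tilde u\}
        -\nu(D+\lambda k\partial_\theta)^2\tilde u .
\end{aligned}
\end{equation}
When $\theta$ is included in the chain rule with phase $\lambda\varphi$, the momentum
residual and the divergence in \eqref{NS} are exactly
\begin{equation}\label{trueres}
 \cG^u+\cG^o+\lambda(\cG^\varphi+\cG^n)\partial_\theta\tilde u,\qquad
 \cG^d+\lambda\partial_\theta\cG^n .
\end{equation}
Here we used
$\av{\tilde u\cdot D\tilde u+\omega\partial_\theta\tilde u}=D\cdot\av{\tilde u\otimes\tilde u}$.
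Apart from the product $\nu\lambda^2$, the system \eqref{system} contains no positive
power of $\lambda$. This is what allows amplitudes much larger than $1/\lambda$.

\begin{proposition}\label{layer}
Assume (H1)--(H3). Suppose that a $j$-ready wave with wave vector $\kappa$ is given
along the core, with the propagator bounds and weights of Lemma~\ref{turn} for
$R=R_{j-1}$. Condition (W4) is not needed. Let
\[
 \lambda^{-1}\le|\eps|\le G^{-1},\qquad 0\le\nu\lambda^2\le G^{-1},\qquad
 \iota=|\eps|+\lambda^{-1}+\nu\lambda^2 .
\]
There are $\bT$-invariant tubes $S^\circ\subset S$ about the lifted core circle, a
phase $\varphi_0$ on $S$, and moderate profiles $v,\pi_0$ supported in $S^\circ$.
They are independent of $\eps$ and $\nu$. On the core, $D\varphi_0=\kappa$ and $v$ is
the amplitude \eqref{vform} of the ready wave. Moreover $|v|_{\mu,\tilde w}$ is
moderate and $|v|\le R_{j-1}^C$.

There is also $\mathbf Z$, continuous in $\eps$, with $\cG(\mathbf Z)=\cO(e^{-2N})$,
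$\varphi(\tau)=\varphi_0(\tau)$, and $\tilde u,\pi$ supported in $S^\circ$. It
satisfies
\begin{equation}\label{layerbound}
\begin{gathered}
 (\bar u-V,\ \varphi-\varphi_0,\ \tilde u-\eps v\sin\theta,\ \pi-\eps\pi_0)
   =\mathbf Z_1+\mathbf Z_2,\\
 \mathbf Z_1=\cO(\nu G+e^{-R_{j+1}/2}),\qquad
 |\mathbf Z_2|_{\mu,w}\le\iota|\eps|G^{1/2},
\end{gathered}
\end{equation}
for a moderate $\mu$. The last two components of $\mathbf Z_1$ vanish.
\end{proposition}

\begin{proof}
\textbf{Step 1. The tube and the leading wave.}
Let $\ell=\Lambda^{-C}$, with $C$ large. Let $S^\circ$ and $S$ consist of the
characteristics of $\bT$ that, at time $t_c$, are within distance $\ell$ and $8\ell$
of the lifted core circle. Since $L|I|$ is small, these distances change by a factor
less than two on $I$. By (H3), $S\subset S_{j-1}^\circ$.

Let $(r_0,z_0)$ be the core at time $\tau$. Solve
\[
 \bT\varphi_0=0,\qquad \varphi_0(\tau)=\kappa(\tau)\cdot(r-r_0,z-z_0).
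\]
Then $k_0=D\varphi_0$ solves the first equation in \eqref{ray} along every
characteristic. The coefficients on $S$ differ from their core values by
$O(\Lambda^C\ell)$. By Duhamel's formula, the core bound for the propagator holds on
all of $S$, with an extra factor two. Lemma~\ref{transport} shows that $\varphi_0$
and $k_0$ are moderate, with constants independent of $\ell$. After decreasing
$\ell$, the same argument extends the propagator bounds (W1) and (W2) for $(W,A)$ to
all of $S$.

At time $t_c$, multiply the core value of $(W,A)$ by a Gevrey-2 cutoff supported in
$S^\circ$ and equal to one on the core. Solve \eqref{ray} forward and backward, and
define $v$ by \eqref{vform}. Lemma~\ref{transport} gives the stated bounds on $v$.
There is a profile $\pi_0$, with the same weighted bound, such that
\begin{equation}\label{seed}
 (\bT v+v\cdot DV)\sin\theta+k_0\partial_\theta\pi_0=0,\qquad k_0\cdot v=0 .
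\end{equation}

\step{Step 2. A linear inverse.}
Linearize $\cG$ at $\mathbf Z_0=(V,P,\varphi_0,0,0)$, and omit the terms containing
$\lambda^{-1}$ or $\nu$. The resulting system is triangular:
\begin{gather*}
 \mathcal L(\delta\bar u,\delta\bar p)=(f^u,f^d),\qquad
 \bT\delta\varphi+\delta\bar u\cdot k_0=f^\varphi,\\
 \bT\delta\tilde u+\delta\tilde u\cdot DV+k_0\partial_\theta\delta\pi=f^o,\qquad
 k_0\cdot\delta\tilde u=f^n .
\end{gather*}
Solve the first equation approximately by Proposition~\ref{mean}. Solve the second
on $S$ with $\delta\varphi(\tau)=0$. In the last pair, subtract $f^nk_0/|k_0|^2$ and
write the remainder in the form \eqref{vform}. This gives \eqref{ray} with a source,
to which Lemma~\ref{transport} applies by (W1). The component along $k_0$ then
determines $\delta\pi$.

We obtain a linear operator $\mathcal I$ of moderate norm for the weight $w$. It is
a right inverse up to a relative error $\lambda_{j-2}^{-1/5}$. It preserves support
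in $S^\circ$ for the oscillating components. The mean pressure enters \eqref{system}
linearly, so it needs no separate estimate.

\step{Step 3. The iteration.}
Starting near $\mathbf Z_0$, repeatedly replace $\mathbf Z$ by
$\mathbf Z-\mathcal I\cG(\mathbf Z)$. Every term of \eqref{system} omitted in Step~2
contains a factor $\lambda^{-1}$, a factor $\nu$, or two factors of
$\mathbf Z-\mathbf Z_0$. It contains at most two derivatives $D$ and two derivatives
$\partial_\theta$, counting those in $k$ separately. By \eqref{alg}, one iteration
enlarges $\mu$ by a factor $1+C/N$ and multiplies the weighted norm of the residual
by at most
\[
 \lambda_{j-2}^{-1/5}
 +\lambda_{j-1}^C\bigl(|\mathbf Z-\mathbf Z_0|_{\mu,1}+\lambda^{-1}+\nu\lambda^2\bigr).
\]
Here the norm of $\mathbf Z-\mathbf Z_0$ is taken over the two successive iterates.
This factor is at most $e^{-1}$ as long as
$|\mathbf Z-\mathbf Z_0|_{\mu,1}\le G^{-1/2}$. After $3N$ iterations, $\mu$ is still
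moderate. The total change is at most $\Lambda^C$ times the starting residual, which
closes the smallness assumption in both applications below.

First start from $\mathbf Z_0$. Its residual is
$\cO(e^{-R_{j+1}}+\nu\lambda_{j-1}^C)$ and has no oscillating part. None is created,
so we may use the weight $\exp(R_{j-1}^{1/10}(t-t_*))\ge G^{-1/4}$. This produces
$\mathbf Z_1$ and a residual $\cO(e^{-3N})$.

Now add $(\eps v\sin\theta,\eps\pi_0)$ to $(\tilde u,\pi)$. By \eqref{seed}, the new
residual is at most $\iota|\eps|\lambda_{j-1}^C$ in the weight $\tilde w$. By (W3)
and \eqref{scales}, it is at most $\iota|\eps|G^{1/4}$ in the weight $w$. A second
run of the iteration produces $\mathbf Z_2$ and the required residual. The
construction consists of finitely many operations that are continuous in $\eps$.
\end{proof}

\section{Closing the stage induction}\label{sec:ind}

\subsection{The sequence of approximate Euler flows}

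\begin{proposition}\label{stages}
There are times
\[
 \tau_1=\tau_2=0,\quad t_1=\frac3{R_0},\quad t_j-\frac1{R_j}<t_{j+1}<t_j,\quad
 \tau_{j+2}=t_j-\frac3{R_j},
\]
and profiles $V_j$ on $I_j=[\tau_j,t_j]$, such that the hypotheses of
Proposition~\ref{layer} hold on $I_j$ at every stage. For $j\ge2$, (W4) holds too.
We have $[V_j^\flat]_{\lambda_j^2}\le C$, and the Euler residual and the divergence
of $V_j^\flat$ are at most $e^{-R_{j+1}}$ in the same norm. For $j\ge2$,
\begin{equation}\label{smallhist}
 [V_j^\flat-V_{j-1}^\flat]_{\lambda_j^2}\le\exp(-R_{j-1}^{1/3}),\qquad
 \|\nabla V_j^\flat\|_\infty\le R_{j-1}^C\qquad\text{on }[\tau_j,\tau_{j+1}].
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1. The base and the first wave.}
Fix a compactly supported, axisymmetric, solenoidal Gevrey-2 field which near
$(r,z)=(1,0)$ has $u_r=z/r$, $u_z=0$ and $\Gamma=1-z$. Let $V_0$ be its local Euler
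solution. It is Gevrey-2 in space and time; this is classical, and also follows from
Step~2 of the proof of Proposition~\ref{history}. Take as core the particle that
starts at $(1,0)$.

If $k=E$ at time zero, then $a=0$, $a'=-4$ and $b=-\frac12$ there. We instead
prescribe $k=E$ at the nearby time $t_1$, and choose $(W,A)(t_1)$ as in (R2). Then
(R1) and (R2) hold on $I_1$, and (R3) follows from \eqref{taylor}. Take
$w=\tilde w=1$ and $t_c=0$.

\step{Step 2. Adding layer $j$.}
For each $m\in[m_1,m_2]$, apply Proposition~\ref{layer} with $\nu=0$ and
$\eps=\alpha(m)/\lambda_j$. Note that $1\le|\alpha|\le R_j^5$. Put
\[
 V_j=\bar u+\tilde u,\qquad U_j=\eps v\sin\theta,\qquad \varphi_j=\varphi,
 \qquad S_j^\circ=S^\circ,\qquad S_j=S.
\]
The remainder in \eqref{layerbound} is $\cO(\lambda_j^{-2}G_j)$. Together with
\eqref{trueres}, this gives (H1) and (H2) for the new level. The increments of
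$V_j$ are summable, so the bound $V_j=\cO(1)$ is uniform in $j$.

Let the new core be the particle of $V_j^\flat$ that coincides with the old core at
time $t_c$. The two lifted vector fields differ by $\cO(\lambda_j^{-1}G_j^C)$,
including the speed in the new angle. Their Lipschitz constants are at most $L$. So
the lifted cores differ by $O(\lambda_j^{-2/3})$ in $C^3(I_j)$, and $\theta_j$ is
that close to zero on the new core. By \eqref{adds}, the coefficients along the new
core satisfy \eqref{newcoef}, continuously in $m$.

Apply Lemma~\ref{turn} with $\hat\tau=\tau_{j+1}$. It selects $m$, the time
$t_{j+1}$, the next ready wave and its weights. The bounds on $|E|$ and $J$ in
\eqref{coef} persist because their changes are summable. The equation for
$\hat\zeta$ follows from the smallness of the residual.

\step{Step 3. Removing the oldest angle.}
Restrict to $I_{j+1}$. If $j\ge3$, substitute
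$\theta_{j-2}=\lambda_{j-2}\varphi_{j-2}$ in every profile. The frequency bounds
become at most $\lambda_{j-2}\Lambda_j^C\le\Lambda_{j+1}^2$. Thus the exponents in
the word ``moderate'' do not grow with the stage. After this substitution,
$S_j^\circ$ still contains the $\Lambda_{j+1}^{-2}$-neighborhood of the new lifted
core circle, which is (H3). Also $|I_{j+1}|\le3/R_{j-1}$.

The bounds for the full traces follow in the same way. Finally, for $j\ge2$ the time
$\tau_{j+1}$ precedes the time $t_c$ of layer $j$. So \eqref{smallhist} follows from
(W4) and \eqref{layerbound}.
\end{proof}

\subsection{An exact earlier history}

By \eqref{smallhist}, the jump from $V_j$ to $V_{j+1}$ at time $\tau_{j+1}$ is much
smaller than the reciprocal of the stability constant accumulated up to that time.
We can therefore solve the Euler equations backward.

\begin{proposition}\label{history}
Let $n\ge3$ and $G=G_n$. Let $u_*$ be solenoidal, with
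$[u_*-V_{n-1}^\flat(\tau_n)]_G\le\lambda_n^{-3/2}$. Then the Euler solution with
$u(\tau_n)=u_*$ exists on $[0,\tau_n]$ and satisfies
\[
 \int_0^{\tau_n}\|\nabla u\|_\infty\,dt\le R_{n-2}^C,\qquad [u]_{G^C}\le G^C,\qquad
 \|u(0)\|_{H^m}\le C_m\quad(m\ge0),
\]
with $C_m$ independent of $n$.
\end{proposition}

\begin{proof}
\textbf{Step 1. Sobolev bounds.}
Fix $m\ge3$. On $[\tau_j,\tau_{j+1}]$, for $2\le j<n$, put $e=u-\PP V_j^\flat$. The
divergence of $V_j^\flat$ has bounded support, so applying $\PP$ changes
$V_j^\flat$ by no more than the size of the residual. Let $\mu=\lambda_j^4$ and
$\|e\|_*=\sum_{i\le m}\mu^{-i}\|\nabla^ie\|_2$. For $i\ge1$, the derivatives of
$V_j^\flat$ of order $i+1$ are at most $C_i\mu^i$. The usual energy estimate gives
\[
 \Bigl|\frac d{dt}\|e\|_*\Bigr|
 \le C_m\bigl(R_{j-1}^C+\mu^3\|e\|_*\bigr)\|e\|_*+C_me^{-R_{j+1}}.
\]
There is $j(m)$ such that the following holds for $j\ge j(m)$. If
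$\|e(\tau_{j+1})\|_{H^m}\le3\lambda_{j+1}^{-1}$, then $u$ extends back to $\tau_j$,
and $\|e\|_{H^m}\le\lambda_{j+1}^{-1/2}$ on the interval. By \eqref{smallhist}, the
same hypothesis then holds at $\tau_j$ for the preceding index. It holds at $\tau_n$
by assumption.

If $R_*$ is large, we may take $j(m)=2$ for $m\le7$. This gives existence, the
Lipschitz bound, and $\|u\|_{H^7}\le G$. For larger $m$, it bounds $\|u\|_{H^m}$ at
time $\tau_{\min(n,j(m))}$ by a constant depending only on $m$. The Lipschitz
integral before that time is also bounded in terms of $m$. Persistence of regularity
gives the bound at time zero.

\step{Step 2. Gevrey bounds.}
Let $\mathcal E_m=\max_{|\gamma|=m}\|\partial^\gamma u\|_2$ and
$\mu(t)=G^C\exp(C\int_t^{\tau_n}\|\nabla u\|_\infty)$. By \eqref{scales},
$\mu\le G^{C+1}$. We claim that $\mathcal E_m\le\mu^{m-4}m!^2$ for $m\ge5$. This is
known for $m\le7$. For $m\ge8$, up to the equivalence of the finitely many energy
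inequalities of order $m$,
\[
 |\mathcal E_m'|\le Cm\|\nabla u\|_\infty\mathcal E_m
  +C\sum_{2\le i\le(m+1)/2}\binom mi\|\nabla^iu\|_\infty\,\mathcal E_{m+1-i}.
\]
Sobolev embedding bounds $\|\nabla^iu\|_\infty$ by derivatives of order at most
$i+2\le m-1$. By induction, the sum is at most
\[
 CG\mu^{m-5}m!^2\sum_{2\le i\le(m+1)/2} i^4m^2\binom mi^{-1}\le CG\mu^{m-5}m!^2 .
\]
Gronwall's inequality proves the claim. Time derivatives follow from the equation,
as in Lemma~\ref{transport}.
\end{proof}

\section{From the last approximation to an exact solution}\label{sec:exact}

Fix $n\ge3$, and write $G=G_n$, $N=R_{n+2}$, $\tau=\tau_n$ and $T=t_n$. Apply
Proposition~\ref{layer} at stage $n$ with
\begin{equation}\label{last}
 \eps=G^{-C_3},\qquad 0\le\nu\le\eps\lambda_n^{-2}.
\end{equation}
The large constant $C_3$ is fixed at the end of this section. The constants $C$ in
this section do not depend on it. A quantity is \emph{negligible} if it is
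$O(e^{-cN})$. Multiplication by $\lambda_n^C$ or by $\exp(R_{n-1}^C)$ preserves this
property.

\subsection{Labels and frequency truncation}

Substitute the two lower phases, and keep the last angle $\theta$. On $[\tau,T]$,
let $X$ be the flow of $\bar u$. On $[0,\tau]$, let $X$ be the flow of the solution
from Proposition~\ref{history} with $u_*=\PP\bar u(\tau)$. The hypothesis of that
proposition follows from \eqref{layerbound} and (W4).

Choose the labels $y$ as follows. Let $X(\tau,\cdot)$ be an axisymmetric Gevrey
diffeomorphism which rotates a fixed meridional disc about the core and is the
identity outside a larger disc. Choose the angle so that on the tube
\[
 \lambda_n\varphi(\tau,X(\tau,y))=\lambda y_3+\text{const},\qquad
 \lambda:=\lambda_n|\kappa(\tau)|\in[\lambda_n/G,\lambda_nG].
\]
We absorb the constant into $\theta$. Since $\cG^\varphi$ is negligible, this
identity persists on $[\tau,T]$ up to a negligible error.

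On both time intervals,
\begin{equation}\label{Xbound}
 [X-\mathrm{id}]_{G^C}\le G^C .
\end{equation}
On $[0,\tau]$ this follows from \eqref{flow} and Proposition~\ref{history}. On
$[\tau,T]$ we use the lifted field $D_t+\bar u\cdot D$. It differs from the fields
that preserve the tubes by much less than the gaps between inner and outer tubes. So
a trajectory that meets an inner tube stays in the corresponding outer tube. Near
each label, $X$ is therefore the trace of the lifted flow in the relevant angles.
That flow has Lipschitz constant at most $L+1$, so the argument for \eqref{flow}
applies to it.

From now on, $D=\nabla_y+\lambda e_3\partial_\theta$. Put
\[
 F=\nabla_yX,\quad \cJ=\det F,\quad \cC=\cJ F^{-1},\quad
 \nabla^F=F^{-T}D,\quad \Delta^F=\nabla^F\cdot\nabla^F,\quad M=F_tF^{-1}.
\]
Then $\cJ$ is bounded above and below by absolute constants, and
\begin{equation}\label{Mint}
 \int_0^\tau\|M\|_\infty\,dt\le R_{n-2}^C,\qquad
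 \int_\tau^T\|M\|_\infty\,dt\le R_{n-1}^C .
\end{equation}
We also have $\cJ\,\nabla^F\cdot U=D\cdot(\cC U)$ and
$U\cdot\nabla^F=\cJ^{-1}(\cC U)\cdot D$. If $U(t,y,\theta)$ solves
\begin{equation}\label{lifted}
 \partial_tU+(U-X_t)\cdot\nabla^FU+\nabla^Fp=\nu\Delta^FU,\qquad\nabla^F\cdot U=0,
\end{equation}
then $u(t,X(t,y))=U(t,y,\lambda y_3)$ solves \eqref{NS}.

On $[\tau,T]$, the field $X_t+\tilde u$ solves \eqref{lifted} up to a negligible
error, by \eqref{trueres}. On $[0,\tau]$, set $\tilde u=\pi=0$; there $X_t$ solves
\eqref{lifted} with $\nu=0$.

Let $\xi\in\R^3\times\mathbb Z$ be the frequency dual to $(y,\theta)$, and let $P_B$
be the projection onto $|\xi|\le B$. Apply $P_B$ to $X-\mathrm{id}$, $\tilde u$,
$\pi$ and the label gradient of the mean pressure, where $B=G^C$. By the Gevrey
bounds, the changes are negligible, together with all their derivatives in a
Gevrey-2 norm with frequency $G^C$. We keep the same notation for the truncated
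fields, and for the quantities derived from them.

Let $\Pi$ be the orthogonal projection onto $D$-gradients, and set
\[
 U^a=\cC^{-1}(1-\Pi)\,\cC(X_t+\tilde u).
\]
This changes the field and its time derivative by negligible amounts. For nonzero
$\theta$-modes, this holds because the symbol of $D$ has modulus at least
$\lambda/2$ on the frequencies present. For the $\theta$-average, it holds because
$\dv\bar u$ was negligible and had bounded support before truncation. Renaming the
oscillating part, we have
\[
 U^a=X_t+g+\tilde u,\qquad \nabla^F\cdot U^a=0 .
\]
Here $g$ is negligible and independent of $\theta$. The field $\cC\tilde u$ has
frequencies $|\xi|\le3B$ and satisfies $D\cdot(\cC\tilde u)=0$. Both $\tilde u$ and
$\pi$ have size at most $\eps G^C$.

\subsection{An analytic energy estimate}

Let $\varrho_0=G^{-C_2}$, with $C_2$ large. For $\varrho\in[\varrho_0/2,\varrho_0]$
define
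\[
 \|f\|_\sigma=\bigl\|(1+\varrho_0^2|\xi|^2)^{\sigma/2}e^{\varrho|\xi|}\hat f\bigr\|_{L^2(\R^3\times\mathbb Z)} .
\]
All the coefficients above are analytic in a strip of width $G^{-C}$, with bounds
$G^C$. For $\sigma\ge5/2$ these norms are algebra norms, with constant $G^C$, and
$\|\partial f\|_{5/2}\le\varrho_0^{-1}\|f\|_{7/2}$.

Let $f^a$ be the residual of $U^a$ in \eqref{lifted}. On $[\tau,T]$ it is negligible
in $L^2$ and is at most $\lambda^C$ at radius $4\varrho_0$. By interpolation it is
negligible in the norms just defined, together with $\partial_\theta f^a$. The same
argument applies to $g$. On $[0,\tau]$, the residual is negligible apart from the
term $-\nu\Delta^FX_t$, whose norm is at most $\nu G^C$.

\begin{lemma}\label{energy}
Let $\varrho$ decrease at speed $\varrho_0/8$ in the direction of integration.
Consider
\begin{equation}\label{linear}
 \partial_te+Me+\nabla^Fp=\nu'\Delta^Fe+f,\qquad\nabla^F\cdot e=0,
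\end{equation}
either forward in time with $\nu'=\nu$, or backward with $\nu'=0$. In the direction
of integration,
\[
 \frac d{dt}\|e\|_3^2+c\|e\|_{7/2}^2
 \le C(1+\|M\|_\infty)\|e\|_3^2+C\|f\|_{5/2}^2 .
\]
\end{lemma}

\begin{proof}
Let $\mathsf m(\xi)$ be the weight in one of the norms, with $\sigma\le4$. Then
\[
 |\mathsf m(\xi)/\mathsf m(\xi')-1|\le C\varrho_0|\xi-\xi'|e^{C\varrho_0|\xi-\xi'|}.
\]
So conjugation by the weight changes multiplication by any of our coefficients by an
operator of $L^2$ norm at most $\varrho_0G^C$. Here $C$ is independent of $C_2$. In
particular, multiplication by $M$ has norm at most $\|M\|_\infty+1$.

The projection onto $\nabla^F$-gradients is
\[
 \cQ=F^{-T}\bigl(\Pi\,\cJ F^{-1}F^{-T}\,\Pi\bigr)^{-1}\Pi\,\cC,
\]
where the inverse is taken on the range of $\Pi$. This projection is orthogonal in
$L^2(\cJ\,dy\,d\theta)$. Each factor has norm at most $G^C$, and $\Pi$ commutes with
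the weight. If $C_2$ is large, $\cQ$ is therefore bounded by an absolute constant in
each of the norms.

We have $\cC^{-1}\cC_t=\tr M-M$, and $\Delta^F$ commutes with $\nabla^F$. Hence
\eqref{linear} is equivalent, for solenoidal data, to
\begin{equation}\label{projected}
 \partial_te=\nu'\Delta^Fe+(1-\cQ)(f-Me)-\cQ(\tr M-M)e .
\end{equation}
Indeed, \eqref{projected} gives
$\partial_t(\cJ\nabla^F\cdot e)=\nu'\cJ\Delta^F(\nabla^F\cdot e)$ for every $f$, so
the constraint is preserved.

Pair \eqref{projected} with $e$ in the norm $\|\cdot\|_3$. The conjugate of
$F^{-1}F^{-T}$ is still bounded below by $G^{-C}$. The viscous term is thus at most
$\nu G^C\|e\|_3^2\le\|e\|_3^2$. The decrease of $\varrho$ contributes at most
$-c\|e\|_{7/2}^2+C\|e\|_3^2$. The source contributes at most
$C\|f\|_{5/2}\|e\|_{7/2}$.
\end{proof}

We use the lemma with sources that depend on the unknown. As long as $\|e\|_3$ is
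below a stated threshold, they satisfy
\begin{equation}\label{source}
 \|f\|_{5/2}\le\mathsf d+o(1)\|e\|_{7/2}.
\end{equation}
The last term is absorbed. Gronwall's inequality then bounds $\|e\|_3$ by the datum
plus $\mathsf d$, times $C\exp(C\int\|M\|_\infty)$. In each case this improves the
threshold. The estimate is uniform for Fourier truncations of \eqref{projected}.
Passing to the limit in these truncations gives a solution on the whole interval,
and that solution satisfies the constraint.

\subsection{The viscous history}

We first choose the initial datum. Let $B'=N/\varrho_0$. On $[0,\tau]$, solve
\eqref{linear} backward, starting at radius $\varrho_0$, with $\nu'=0$ and
\begin{gather*}
 f=-f^a+\nu\Delta^FP_{B'}e-g\cdot\nabla^Fe-e\cdot\nabla^F(g+e),\\
 e(\tau)=U^a(\tau+)-U^a(\tau-).
\end{gather*}
By (W4), the datum is at most $G^C\exp(-R_{n-1}^{1/3})$. The truncated viscous
operator has norm at most $\nu\lambda^2G^C\le\eps G^C$. The quadratic term is at
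most $\lambda G^C\|e\|_3\|e\|_{7/2}$. So \eqref{source} holds with
$\mathsf d=\lambda^{-2}G^C$ and threshold $\lambda^{-3/2}$. By \eqref{Mint} and
\eqref{scales}, the Gronwall factor is at most $G$. We obtain
\begin{equation}\label{back}
 \|e\|_3\le\lambda^{-2}G^C,\qquad
 \|\partial_\theta e\|_3\le G^C\exp(-R_{n-1}^{1/3}).
\end{equation}
The second bound, at a slightly smaller radius, comes from the same estimate for the
equation differentiated in $\theta$. That equation is homogeneous, because $f^a$ and
$g$ do not depend on $\theta$ on this interval.

The field $U^-=U^a+e$ solves \eqref{lifted} with residual
$-\nu\Delta^F(1-P_{B'})e$. At radius $3\varrho_0/4$ this residual is negligible. Now
solve \eqref{lifted} forward with $U(0)=U^-(0)$. The difference $e_1=U-U^-$ solves
\eqref{linear} with $\nu'=\nu$ and
\[
 f=\nu\Delta^F(1-P_{B'})e-(g+e)\cdot\nabla^Fe_1-e_1\cdot\nabla^F(g+e+e_1).
\]
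This satisfies \eqref{source} with $\mathsf d$ negligible. Hence $U$ exists on
$[0,\tau]$, and $U(\tau)-U^a(\tau+)$ is negligible at radius $5\varrho_0/8$.

By \eqref{back} and \eqref{Xbound}, the physical datum $u(0)$ differs from that of
Proposition~\ref{history} by at most
\[
 C_mG^{C(m+1)}\bigl(\lambda^{-2}+\lambda^{m+1}e^{-R_{n-1}^{1/3}}\bigr)
\]
in $H^m$. The first term accounts for the $\theta$-average of $e$. The second
accounts for its oscillating part and for the negligible errors. For each $m$, this
bound tends to zero as $n\to\infty$, uniformly over \eqref{Rseq}. Therefore
\begin{equation}\label{data}
 \|u(0)\|_{H^m}\le C^{(m)},
\end{equation}
with constants independent of $n$, of $\nu$, and of the sequence \eqref{Rseq}.

\subsection{The interval of amplification}

On $[\tau,T]$ write $U=U^a+e$. Then
\[
 \mathsf Le+\nabla^Fp=-f^a-e\cdot\nabla^Fe,\qquad
 \mathsf Le=\partial_te+(g+\tilde u)\cdot\nabla^Fe+e\cdot\nabla^FU^a-\nu\Delta^Fe .
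\]
The term $e\cdot\nabla^F\tilde u$ has a coefficient of size $\eps\lambda$. We remove
it by letting the phase move.

Put $\mathbf z=\cC\tilde u$ and $D_3=\partial_{y_3}+\lambda\partial_\theta$. For a
scalar $\psi(t,y)$ with frequencies at most $\lambda/4$, define
\[
 \gamma=-\lambda D_3^{-1}\partial_\theta(\mathbf z\cdot\nabla\psi),\qquad
 \mathcal S\psi=\lambda\psi\,\partial_\theta\tilde u+\gamma\,\cC^{-1}e_3 .
\]
The function $\mathbf z\cdot\nabla\psi$ has zero $\theta$-average and
$y$-frequencies at most $\lambda/2$. On such functions, the multipliers
$\lambda D_3^{-1}\partial_\theta$ and $\lambda D_3^{-1}$ are bounded by $2$. Direct
calculation gives
\begin{equation}\label{cancel}
 D\cdot(\cC\,\mathcal S\psi)=0,\qquad
 \lambda(\gamma+\mathbf z\cdot\nabla\psi)
   =\lambda D_3^{-1}\partial_{y_3}(\mathbf z\cdot\nabla\psi).
\end{equation}
We look for $e=e'+\mathcal S\psi$, where $\nabla^F\cdot e'=0$ and
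\[
 \psi_t=-P_{\lambda/4}\bigl(\cJ^{-1}\av{\cC e'}_3\bigr),\qquad\psi(\tau)=0 .
\]
Let $\eta=\eps^{1/2}$ and $h=\eta(1-\Delta_y)^{1/2}\psi$. We measure the pair
$(e',h)$. Call a term \emph{small} if its norm $\|\cdot\|_{5/2}$ is at most
$\eta G^C\|(e',h)\|_{7/2}$. Then $h_t$ is small.

Let $p^a$ be the approximate pressure. Differentiating the equation for $U^a$ in
$\theta$ gives
$\mathsf L\partial_\theta\tilde u=-\nabla^F\partial_\theta p^a+\partial_\theta f^a$.
Hence
\begin{align*}
 \mathsf L(\lambda\psi\,\partial_\theta\tilde u)
 ={}&-\nabla^F(\lambda\psi\,\partial_\theta p^a)
   +\lambda\,\partial_\theta p^a\,\nabla^F\psi+\lambda\psi\,\partial_\theta f^a\\
 &+\lambda\bigl(\psi_t+g\cdot\nabla^F\psi+\cJ^{-1}\mathbf z\cdot\nabla\psi\bigr)
   \partial_\theta\tilde u\\
 &-\nu\lambda\bigl(2\nabla^F\psi\cdot\nabla^F+\Delta^F\psi\bigr)\partial_\theta\tilde u .
\end{align*}
The first term is a gradient. The second is small because
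$\lambda\partial_\theta p^a$ has size $\eps G^C$. The terms with $f^a$ or $g$ are
small because these factors are negligible.

The viscous terms are small because $\nu\lambda^2\le1$ and $\psi$ has frequencies at
most $\lambda/4$. For the same reason, $\nu\Delta^F(\gamma\,\cC^{-1}e_3)$ is small.
The time derivative of $\gamma\,\cC^{-1}e_3$ is small because it contains a factor
$\eps$ and at most one derivative of $\psi_t$. Transport by $\tilde u$ of $e'$ or of
$\gamma\,\cC^{-1}e_3$ is small because
$\lambda\mathbf z_3=-\partial_\theta^{-1}\nabla_y\cdot\mathbf z$.

Apart from $\partial_te'+Me'-\nu\Delta^Fe'$, the only terms of $\mathsf Le$ that
still carry a factor $\lambda$ add up to
\[
 \lambda\Bigl[\bigl(\psi_t+\cJ^{-1}\av{\cC e'}_3\bigr)
   +\cJ^{-1}(\gamma+\mathbf z\cdot\nabla\psi)
   +\cJ^{-1}\{\cC e'\}_3\Bigr]\partial_\theta\tilde u .
\]
Each of the three parts is small:
\begin{itemize}
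\item The first contains only frequencies above $\lambda/4$, so the factor $\lambda$
 costs at most one derivative of $e'$.
\item The second is handled by \eqref{cancel}. It contains two factors $\eps$ and at
 most two derivatives of $\psi$.
\item In the third, the constraint gives
 $\lambda\{\cC e'\}_3=-\partial_\theta^{-1}\nabla_y\cdot\{\cC e'\}$. We use the right
 side as its definition when solving \eqref{projected}.
\end{itemize}
The remaining linear terms contain a factor $\eps$ and at most one derivative of
$e'$ or $\nabla\psi$. They too are small.

Thus $e'$ solves \eqref{linear} with $\nu'=\nu$, and
\[
 \|(f,h_t)\|_{5/2}\le\mathsf d
   +\bigl(\eta G^C+\lambda^C\|(e',h)\|_3\bigr)\|(e',h)\|_{7/2},
\]
where $\mathsf d$ is negligible. The last term comes from $e\cdot\nabla^Fe$. The
decrease of the radius gives $h$ the same energy inequality as in
Lemma~\ref{energy}. Fix $C_3$ so large that $\eta G^C=o(1)$ here and
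$\eps G^C=o(1)$ in the preceding subsection. Use a sufficiently negative power of
$\lambda$ as the threshold. By \eqref{Mint}, $(e',h)$ exists and stays negligible on
$[\tau,T]$. Since $e'$ satisfies the constraint, $U=U^a+e'+\mathcal S\psi$ solves
\eqref{lifted} exactly. We have proved the following.

\begin{proposition}\label{exact}
Under \eqref{last}, there is a solution $u\in\bigcap_mC([0,T];H^m)$ of \eqref{NS}
that satisfies \eqref{data}. On $[\tau,T]$ it has the form
$u(t,X(t,y))=U(t,y,\lambda y_3)$, where $U-X_t-\tilde u$ is negligible in
$C^2_{y,\theta}$.
\end{proposition}

\section{Dissipation and loss of regularity}\label{sec:end}

Constants may now depend on $C_3$. By (R2), the core amplitude satisfies
$A\ge\frac12$ for $T-G^{-1}\le t\le T$. At these times $|v|\ge c$ on a ball of labels
of radius $G^{-C}$ about the core. By \eqref{layerbound} and
Proposition~\ref{exact}, on that ball
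\[
 \partial_{y_3}(u\circ X)=D_3U=\lambda\eps\bigl(v\cos(\lambda y_3+\text{const})+o(1)\bigr).
\]
The radius of the ball is much larger than $1/\lambda$. Let $\mathcal B_t$ be its
image under $X(t,\cdot)$, a set of measure at most one. Using \eqref{Xbound}, we
obtain
\begin{equation}\label{lower}
 \int_{\mathcal B_t}|\nabla u|\,dx\ge\lambda_nG^{-C},\qquad
 \|\nabla^2u\|_\infty\le\lambda_n^2G^C\qquad(T-G^{-1}\le t\le T).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
Given a small $\nu$, define $R$ by
\[
 2R^{1/4}+C_3R^{1/5}=|\log\nu| .
\]
Iterating $R\mapsto\exp\sqrt{\log R}$ eventually gives a value in the range allowed
for $R_{-3}$. So there is a sequence \eqref{Rseq} with $R_{n-1}=R$, and $n\ge3$ when
$\nu$ is small. For this sequence $\nu=\lambda_n^{-2}G^{-C_3}$, and
Proposition~\ref{exact} applies. Its time $T$ is at most $3/R_0<1$, and its datum
satisfies \eqref{data}. By \eqref{lower} and the Cauchy--Schwarz inequality,
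\[
 \nu\int_0^T\|\nabla u\|_2^2\,dt\ge\nu\lambda_n^2G^{-C}
 \ge\exp(-CR^{1/5})\ge\exp\bigl(-C|\log\nu|^{4/5}\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{euler}]
Fix one sequence \eqref{Rseq}. For each $n\ge3$, apply Proposition~\ref{exact} with
$\nu=0$. At time $T$, some $\partial_iu$ satisfies the first bound in \eqref{lower}.
Put $\mathsf h=\lambda_n^{-1}G^{-C'}$, with $C'$ large. Taylor's formula and the
second bound in \eqref{lower} give
\[
 \|u(T,\cdot+\mathsf he_i)-u(T)\|_{L^p}
 \ge\|u(T,\cdot+\mathsf he_i)-u(T)\|_{L^1(\mathcal B_T)}\ge G^{-C}
\]
for every $1\le p\le\infty$. For $0<s<1$, it follows that
$\|u(T)\|_{B^s_{p,\infty}}\ge c_s\lambda_n^sG_n^{-C}$, which tends to infinity. The
case $s\ge1$ follows by embedding.
\end{proof}

\end{document}
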